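\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=2cm, right=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{mythm}{Theorem}[section]
\newtheorem*{mythm*}{Theorem}
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mylemma}[mythm]{Lemma}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem*{mycor*}{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myex}[mythm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Rel}{\mathcal{R}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}

\title[Deformed Preprojective Algebras and Finite Triangulated Categories]{Deformed Preprojective Algebras and the Classification of Finite Triangulated Categories}
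\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this article we classify the triangulated categories with finitely many indecomposable objects over an algebraically closed field, up to linear equivalence in general and up to triangle equivalence in the algebraic case. The standard ones were classified by Amiot. We show that standardness is automatic unless the characteristic is $2$, $3$ or $5$, and in these characteristics we list all the non-standard categories. There are finitely many for each Auslander-Reiten quiver, and each arises by adding one path to one mesh relation.

Equivalently, we classify the self-injective algebras over which the third syzygy of every simple module is simple, as it is over a preprojective algebra of Dynkin type. In particular we determine all deformations of the preprojective relations by longer paths. Their number turns out to equal the number of rational double points of the same type in Artin's list.
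\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
By the theorem of Gabriel \cite{Ga}, extended to species by Dlab and Ringel \cite{DR}, representation finite hereditary algebras are governed by Dynkin diagrams. The preprojective algebra of such an algebra is self-injective. Outside type $A_1$, each of its simple modules $S$ lies in an exact sequence
\begin{equation}\label{eq:four}
0\to S'\to P''\to P'\to P\to S\to 0
\end{equation}
with projective middle terms and $S'$ simple. This is the almost Koszul complex, studied by Brenner, Butler and King \cite{BBK} for quivers and by S\"oderberg \cite{So} for species. In this paper we answer the converse question: which self-injective algebras have such sequences?

The question has a second form. A triangulated category is called \emph{finite} if it has finitely many indecomposable objects, and its \emph{Auslander algebra} is the endomorphism algebra of their direct sum. Hanihara \cite{Han} showed that the basic self-injective algebras with sequences \eqref{eq:four} are exactly these Auslander algebras, and Muro \cite{Mu} showed that each of them comes from a unique algebraic triangulated category. So we are asking for the triangulated counterpart of Gabriel's theorem.

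The combinatorial half of the answer is known. Following Riedtmann's work on self-injective algebras, Xiao and Zhu \cite{XZ} and Amiot \cite{Am} proved that the Auslander-Reiten quiver has the form $\Gamma=\Z\Delta/\langle g\rangle$ with $\Delta$ Dynkin. Amiot also identified the algebraic categories that are \emph{standard}, meaning that the Auslander algebra is the mesh algebra $\Lambda_\mu$ of $\Gamma$. Non-standard categories do exist. They were found in characteristic $2$ by Riedtmann \cite{Ri} and by Bia\l kowski, Erdmann and Skowro\'nski \cite{BES1}. Our main result lists all of them. In the statement $\Lambda_{\mu+f}$ is the algebra obtained by adding the path $f$ to the mesh relation parallel to it.

\begin{mythm*}(Theorem~\ref{thm:main})
Let $k$ be algebraically closed of characteristic $p\geq0$ and let $\Gamma=\Z\Delta/\langle g\rangle$, where $\Delta\ne A_1$. Let $L$ be the set of positive integers $a$ given by Table~\ref{table}, and put $L=\emptyset$ if $(p,\Delta,g)$ is not in the table. The Auslander algebra of a finite triangulated category with Auslander-Reiten quiver $\Gamma$ is isomorphic to exactly one of
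\[
\Lambda_\mu,\qquad \Lambda_{\mu+f_a}\quad(a\in L),
\]
and all of these occur. There are exactly $1+|L|$ such categories up to $k$-linear equivalence, and exactly $1+|L|$ algebraic ones up to triangle equivalence.
\end{mythm*}

\begin{table}[ht]
\begin{tabular}{c|c|c|c|c}
$p$ & $\Delta$ & $g$ & $L$ & $f_a$\\\hline
$2$ & $A_{2m}$ & $\rho^r$, $r$ odd & $a$ odd, $ar\le 2m-3$ & $\varepsilon^{2+ar}$\\
$2$ & $A_{2m-1}$ & $\tau^{-r}\phi$ & $a$ odd, $ar\le m-2$ & $x^j$\\
$2$ & $D_n$ & $\tau^{-r}$, $r$ odd & $a$ odd, $ar\le n-3$ & $xyx\cdots$ ($j$ letters)\\
$2$ & $D_n$ & $\tau^{-r}\phi$, $r$ even & $a$ odd, $ar\le n-3$ & $xyx\cdots$ ($j$ letters)\\
$2$ & $E_6$ & $\tau^{-1}$ & $a=1$ & $xy$\\
$2$ & $E_6$ & $\tau^{-1}\phi$ & $a=1$ & $y^2$\\
$2$ & $E_6$ & $\tau^{-4}\phi$ & $a=1$ & $yzyzy$\\
$2$ & $E_7$ & $\tau^{-r}$ & $ar\in\{1,3,7\}$ & $(xy)^{j/2}$\\
$2$ & $E_8$ & $\tau^{-r}$ & $ar\in\{1,3,7,13\}$ & $(xy)^{j/2}$\\\hline
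$3$ & $E_6,E_7$ & $\tau^{-r}$ & $ar=2$ & $xy^2$\\
$3$ & $E_6$ & $\tau^{-1}\phi$ & $a=2$ & $xy^2$\\
$3$ & $E_8$ & $\tau^{-r}$ & $ar\in\{2,8\}$ & $(xy^2)^{j/3}$\\\hline
$5$ & $E_8$ & $\tau^{-r}$ & $ar=4$ & $xyxy^2$
\end{tabular}
\medskip
\caption{The non-standard categories. Here $j=1+ar$ and $\phi$ is a diagram automorphism of order two. The glide reflection $\rho$ is defined in Section~\ref{sec:prelim}, and the paths $x,y,z,\varepsilon$ in Section~\ref{sec:obstruction}.}\label{table}
\end{table}

Two consequences are the following. The first removes the standardness assumption from Amiot's theorem, and the second carries this over to species.

\begin{mycor*}(Corollary~\ref{cor:standard})
If $p\notin\{2,3,5\}$, then every finite triangulated category is standard. The connected algebraic ones are orbit categories of derived categories of Dynkin quivers.
\end{mycor*}

\begin{mycor*}(Corollary~\ref{cor:species})
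Over a perfect field of characteristic other than $2,3,5$, a self-injective algebra with sequences \eqref{eq:four} is isomorphic to its associated graded algebra. In particular, the preprojective algebra of a Dynkin species is determined by its associated graded algebra.
\end{mycor*}

Several special cases have been studied before. The first two rows of the table with $r=1$ are the algebras of types $\mathbb{L}$ and $\mathbb{C}$ treated in \cite{BES2,BES3}. The deformed preprojective algebras of \cite{BES1} are defined with an extra relation at the exceptional vertex. We impose no such relation, so our class can be larger, and we do not use the results of these papers. For $g=\tau^{-1}$ the obstruction space that we use is the zeroth Hochschild homology of the preprojective algebra. Its vanishing in good characteristic goes back to Malkin, Ostrik and Vybornov \cite{MOV}. Schedler \cite{Sc} computed it over $\Z$, and we rely on his result. Kaplan \cite{Ka} showed that multiplicative and additive preprojective algebras differ in bad characteristic, and Takashima and Uehara \cite{TU} studied the singularity categories of rational double points in arbitrary characteristic.

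Our method resembles the search for normal forms of singularities. A unipotent group acts on the possible relations, and the tangent spaces to its orbits are computed from cyclic words. Two points need care in positive characteristic. A non-zero obstruction class need not give a new algebra, because derivations need not integrate to automorphisms. We deal with this by showing that the first non-zero class prevents the Euler derivation from lifting. We must also show that no continuous parameters survive in higher degree. For this we combine the closedness of unipotent orbits with a tangent space computation at one well-chosen point.

The sections are arranged as follows. Section~\ref{sec:prelim} fixes notation and quotes known results. In Section~\ref{sec:mesh} we translate the problem into one about deformed mesh relations. In Section~\ref{sec:obstruction} we compute the obstruction space, and in Section~\ref{sec:normal} we study the orbits. Section~\ref{sec:removing} contains the tangent space computations. The main results are proved in Section~\ref{sec:class}, and Section~\ref{sec:examples} compares them with known lists.

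\section{Preliminaries}\label{sec:prelim}
Let $k$ be an algebraically closed field of characteristic $p\ge0$. Finite triangulated categories are assumed to be $k$-linear, Hom-finite and idempotent complete. Paths are composed from left to right.

Let $\Delta$ be a Dynkin diagram of type ADE with Coxeter number $h$. Colour its vertices even and odd so that neighbours have different colours. The quiver $\Z\Delta$ has as vertices the pairs $(i,t)$, where $i\in\Delta_0$ and the \emph{height} $t\in\Z$ has the parity of $i$. It has an arrow $(i,t)\to(i',t+1)$ whenever $i$ and $i'$ are neighbours. So a path in $\Z\Delta$ is a walk in $\Delta$ together with a starting height. We put $\tau(i,t)=(i,t-2)$. For an arrow $\alpha:v'\to v$ we denote the arrow $\tau v\to v'$ by $\sigma\alpha$.

We consider automorphisms $g(i,t)=(\phi(i),t+q)$ of $\Z\Delta$, where $q>0$ and $\phi$ is an automorphism of $\Delta$. There are two kinds.
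\begin{enumerate}
\item[(I)] The map $\phi$ preserves colours and $q=2r$. We write $g=\tau^{-r}\phi$.
\item[(II)] We have $\Delta=A_{2m}$, the map $\phi$ is the reflection and $q=r$ is odd. We write $g=\rho^r$.
\end{enumerate}
The translation quiver $\Gamma=\Z\Delta/\langle g\rangle$ is finite and has no multiple arrows.

\begin{mythm}\cite{XZ,Am}
The Auslander-Reiten quiver of a connected finite triangulated category is isomorphic to $\Z\Delta/\langle g\rangle$ for some $\Delta$ and $g$ as above.
\end{mythm}

For $\Delta=A_1$ the Auslander algebra is semisimple and the category is standard. From now on $\Delta\neq A_1$.

\begin{mythm}\cite{Han,Mu}\label{thm:HM}
Let $\Lambda$ be a basic connected non-semisimple finite dimensional $k$-algebra. Then $\Lambda$ is the Auslander algebra of a finite triangulated category if and only if it is self-injective and $\Omega^3S$ is simple for every simple module $S$. In this case it is the Auslander algebra of a unique algebraic triangulated category, up to triangle equivalence.
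\end{mythm}

Muro classifies algebraic categories by pairs $(\Lambda,I)$, where $I$ is an invertible bimodule stably isomorphic to the third bimodule syzygy of $\Lambda$. In our situation $I$ is indecomposable and not projective, so it is determined by $\Lambda$.

\begin{mylemma}\label{lem:cobound}
Let $c$ be a function from the arrows of $\Z\Delta$ to an abelian group such that $c(\sigma\alpha)+c(\alpha)$ depends only on the target of $\alpha$. Then there is a function $b$ on the vertices with $c(\alpha)=b(v)-b(v')$ for all $\alpha:v'\to v$.
\end{mylemma}

\begin{proof}
The vertices of heights $0$ and $1$ span a tree, on which we can define $b$. The hypothesis lets us extend $b$ upwards and downwards, one height at a time.
\end{proof}

\section{Deformed Mesh Algebras}\label{sec:mesh}
Let $F$ be the path algebra $k\Gamma$ modulo the paths of length greater than $h$, and let $\m$ be its radical. The mesh relation at a vertex $v$ is $\mu_v=\sum\sigma(\alpha)\alpha$, summed over the arrows ending in $v$. Put $\mu=\sum_v\mu_v$.

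A \emph{twisted cycle} is a path in $\Gamma$ of length greater than $2$ from some $\tau v$ to $v$. It lifts to a path from $\tau\tilde v$ to $g^a\tilde v$ in $\Z\Delta$ for some $a\geq1$, which we call its \emph{level}. Its length is $2+aq$. Let $C_a\subset F$ be the span of the twisted cycles of level $a$, and let $C=\bigoplus_aC_a$. We use the notation $C_{\geq a}$ and $C_{>a}$ in the obvious way.

\begin{mydef}
Let $\Rel$ be the affine space $\mu+C$. For $R\in\Rel$ put $R_v=e_{\tau v}Re_v$. The \emph{deformed mesh algebra} of $R$ is $\Lambda_R=F/(R_v\mid v\in\Gamma_0)$.
\end{mydef}

If $g=\tau^{-1}$, then $\Lambda_\mu$ is the preprojective algebra $\Pi$ of $\Delta$. For every $g$ the mesh algebra $\Lambda_\mu$ is self-injective and graded, with socle in degree $h-2$. The sequence
\begin{equation}\label{eq:pres}
e_v\Lambda\to\bigoplus_{v'\to v}e_{v'}\Lambda\to e_{\tau v}\Lambda\to S_{\tau v}\to0
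\end{equation}
is exact for $\Lambda=\Lambda_\mu$, and the kernel of its first map is the socle \cite{Hap,BBK}.

\begin{myprop}\label{prop:mesh}
The Auslander algebras of the finite triangulated categories with Auslander-Reiten quiver $\Gamma$ are exactly the algebras $\Lambda_R$ with $R\in\Rel$.
\end{myprop}

\begin{proof}
Let $\Lambda$ be such an Auslander algebra, and choose an irreducible morphism for each arrow. The Auslander-Reiten triangles give projective presentations of the radicals of the indecomposable projectives. So $\Lambda$ is the completed path algebra of $\Gamma$ modulo one relation for each $v$. This relation has the form $\sum c_\alpha\sigma(\alpha)\alpha$ plus twisted cycles, with all $c_\alpha\neq0$.

We normalize the scalars. Lift $c$ to $\Z\Delta$ and choose $s_\alpha\in k^\times$ with $c_\alpha s_{\sigma\alpha}s_\alpha=1$, which can be done along each $\sigma$-orbit. By Lemma~\ref{lem:cobound} we have $s_{g\alpha}/s_\alpha=b(v)/b(v')$ for $\alpha:v'\to v$ and some function $b$. Since $\langle g\rangle$ acts freely, we can write $b(v)=b'(v)/b'(gv)$. Then $s'_\alpha=s_\alpha b'(v)/b'(v')$ is $g$-invariant, and $c_\alpha s'_{\sigma\alpha}s'_\alpha$ depends only on $v$. After rescaling arrows and relations we therefore have all $c_\alpha=1$. Now $\gr\Lambda$ is a quotient of $\Lambda_\mu$, so $\rad^{h-1}\Lambda=0$ and $\Lambda\cong\Lambda_R$ for some $R$.

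Conversely, let $\Lambda=\Lambda_R$ and put $d_n(v)=\dim e_v\Lambda/\rad^n$. The relation $R_v$ gives an exact sequence \eqref{eq:pres}. It stays exact when we divide the three projective terms by $\rad^{n-2}$, $\rad^{n-1}$ and $\rad^n$. Hence
\[
d_n(\tau v)\ \ge\ 1+\sum_{v'\to v}d_{n-1}(v')-d_{n-2}(v).
\]
For $R=\mu$ this is an equality when $n\le h$. Since $\gr\Lambda$ is a quotient of $\Lambda_\mu$, induction on $n$ gives $\gr\Lambda=\Lambda_\mu$. So the modules $e_v\Lambda$ have pairwise non-isomorphic simple socles, and $\Lambda$ is self-injective. Counting dimensions shows that the first map in \eqref{eq:pres} has a simple kernel. Theorem~\ref{thm:HM} now gives a triangulated category, and \eqref{eq:pres} shows that its Auslander-Reiten quiver is $\Gamma$.
\end{proof}

\section{The Obstruction Space}\label{sec:obstruction}
We call a derivation $D$ of $F$ \emph{positive} if it kills the vertices and sends the arrows into $\m^2$.

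\begin{mydef}
For $R\in\Rel$ let $I_R=(R)\cap C$, and let
\[
T_R=I_R+\{D(R)\mid D\text{ a positive derivation}\}\subset C.
\]
The subspace $T_\mu$ is graded, and we put $H_a=C_a/(T_\mu\cap C_a)$.
\end{mydef}

The $\mu_v$ are linearly independent, so $I_R=(\m RF+FR\m)\cap C$.

To describe $H_a$ we choose a \emph{core} in $\Delta$. In case (I) it is a vertex $\omega$ fixed by $\phi$, which we take to be even. It is the branch vertex in types D and E, the middle vertex in type A if $\phi\ne1$, and an end vertex otherwise. In case (II) the core is the middle edge. The components of the complement of the core are the \emph{arms}.

To each arm we attach a \emph{letter}, the walk of length two from the core into this arm and back. If the arm of the letter $x$ has $n_x-1$ vertices, then $x^{n_x}=0$ modulo the mesh relations on this arm. We name the letters $x,y,z$, with
\[
(n_x,n_y,n_z)=(2,2,n-2)\text{ for }D_n,\qquad (n_x,n_y,n_z)=(2,3,n-3)\text{ for }E_n.
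\]
In type D an involution $\phi$ is taken to swap $x$ and $y$. In case (II) we write $\varepsilon$ for a step along the core and $x$ for either letter. Words in Table~\ref{table} are read from a vertex of the core of height $0$.

Let $F'$ be $F$ modulo the $\mu_v$ with $v$ not over the core. Let $e$ be the sum of the vertices over the core, and put $A=eF'e$. Each walk from the core into one arm and back equals a signed power of its letter in $F'$. It follows that $A$ is generated by the letters (and $\varepsilon$), placed at the vertices over the core. Apart from the bound on the length, the only relations are $x^{n_x}=0$.

\begin{mythm}\label{thm:H}
If $a\notin L$, then $H_a=0$. If $a\in L$, then $H_a$ is one-dimensional and spanned by $f_a$.
\end{mythm}

\begin{mylemma}\label{lem:words}
In case (I) put $j=1+ar$ and $\psi=\phi^a$. Then $H_a$ is the span of the words of length $j$ in the letters, modulo the following relations.
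\begin{enumerate}
\item $xw=w\psi(x)$ for letters $x$, and $w=\phi(w)$.
\item The ideal generated by the sum of the letters and the powers $x^{n_x}$.
\item $x^j=0$ for each letter $x$ fixed by $\psi$.
\end{enumerate}
The class of a word does not depend on its starting height. If $\phi=1$, then $H_a$ is the degree $2j$ part of $\Pi/[\Pi,\Pi]$.
\end{mylemma}

\begin{proof}
Let $D$ send an arrow $\beta$ to a parallel path $w$ and the other arrows to zero. Then $D(\mu)=\sigma(\beta)w+w\sigma^{-1}(\beta)$. So $H_a$ is $C_a$ modulo mesh relations and the \emph{rotation rule}
\[
\gamma w=-w\,\tau^{-1}(\gamma)
\]
for arrows $\gamma$. A twisted cycle of level $a$ lifts to a walk of length $2j$ from some $i$ to $\psi(i)$. Rotation raises the starting height by one. Two rotations give the operator $\vartheta$ that moves the first two steps to the end and applies $\psi$ to them.

Using rotation we bring the starting height to $0$. What remains of the identification by $g$ is the relation $w=\phi^{-1}\vartheta^rw$. The operators $\phi$ and $\vartheta$ commute and $\vartheta^j=\psi$, so $(\phi^{-1}\vartheta^r)^a=\vartheta^{-1}$. Hence $H_a$ is the span of the walks of length $2j$ from an even vertex $i$ to $\psi(i)$, modulo $\vartheta$, $\phi$ and the mesh relations. This proves the last two assertions.

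A walk that avoids $\omega$ stays in an arm fixed by $\psi$, and we claim that it is zero in $H_a$. Indeed, by the mesh relations it is a signed power of the outward loop at its starting vertex. One rotation and the mesh relations move this power one vertex further out, and at the tip it vanishes. The same argument proves (3). A walk that meets $\omega$ can be rotated to start there, and is then a signed word or zero. So the words span $H_a$, and they satisfy (1)--(3).

For the inverse map, send a walk avoiding $\omega$ to zero. Send any other walk to its image in $A$, after rotating it to start at $\omega$. By (1) the choice of rotation does not matter. We check the mesh relations. Those at $\omega$ are covered by (2). A mesh relation at another vertex holds in $A$ if the rest of the walk meets $\omega$. If the rest avoids $\omega$, each term either avoids $\omega$ or is $\pm x^j$ for a letter fixed by $\psi$, and so it is sent to zero.
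\end{proof}

\begin{mythm}\cite{Sc}\label{thm:Sch}
Let $\Pi$ be the preprojective algebra of $\Delta$ over $\Z$. The degree $2j>0$ part of $\Pi/[\Pi,\Pi]$ is zero, with the following exceptions.
\begin{enumerate}
\item It is $\Z/2$ for $D_n$ and even $j\le n-2$, for $E_6$ and $j=2$, for $E_7$ and $j=2,4,8$, and for $E_8$ and $j=2,4,8,14$.
\item It is $\Z/3$ for $E_6$, $E_7$ and $j=3$, and for $E_8$ and $j=3,9$.
\item It is $\Z/5$ for $E_8$ and $j=5$.
\end{enumerate}
\end{mythm}

In type E we compute with \emph{necklaces}, that is, words in $x,y$ up to rotation. Put $U=xy$ and $V=xy^2$. Modulo $x^2$ and $y^3$, every non-zero necklace of length at least three is a necklace in $U$ and $V$. We use the following counting rule. Modulo commutators, $w(x+y)^n$ is the sum of all necklaces of the right length, each counted as many times as $w$ occurs in one of its minimal periods.

\begin{proof}(Theorem~\ref{thm:H})
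We begin with case (I).

\textbf{The case $\psi=1$.} If $\phi=1$, the dimensions are given by Theorem~\ref{thm:Sch}, and we only need generators. We eliminate $z=-(x+y)$. In type D only the alternating word survives. In type E there is at most one necklace for each $j\le5$, namely $U$, $V$, $U^2$ and $UV$. For larger $j$ we use the relations $w(x+y)^{n_z}=0$.
\begin{itemize}
\item For $j=8$ the necklaces are $U^4$ and $UV^2$. The word $w=xyxy$ in type $E_7$, or $w=xyx$ in type $E_8$, gives $U^4+UV^2=0$.
\item For $j=9$ the necklaces are $U^3V$ and $V^3$. The word $w=Vx$ gives $U^3V+V^3=0$.
\item For $j=14$ the necklaces are
\[
W_1=U^7,\quad W_2=U^4V^2,\quad W_3=U^3VUV,\quad W_4=(U^2V)^2,\quad W_5=UV^4.
\]
The words $U^4x$, $U^3V$, $U^2Vxy$ and $VUVx$ give $W_1+W_2$, $W_2+W_3$, $W_2+W_3+W_4$ and $W_3+W_5$. So for $p=2$ we have
\begin{equation}\label{eq:14}
W_1=W_2=W_3=W_5\ne0,\qquad W_4=0.
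\end{equation}
\end{itemize}

If $\phi\neq1$, we must also take $\phi$-coinvariants, and the order of $\phi$ divides $a$. If the order is $3$, then $\Delta=D_4$ and $j\ge4$, so $H_a=0$. If the order is $2$, then $j$ is odd. This leaves only $E_6$ with $p=3$, $a=2$ and $r=1$. This class survives, because $\phi(xy^2)=x(x+y)^2=xy^2$ modulo commutators.

\textbf{The case $\psi\neq1$.} Here the relation $w=\phi(w)$ follows from rotation.

In type $A_{2m-1}$ we have $y=-x$ and $x^m=0$. The only other relation is $x^j=x^{j-1}y=-x^j$. So $H_a\ne0$ exactly when $p=2$ and $j<m$.

In type $D_n$, with $\psi$ swapping $x$ and $y$, we eliminate $z$ and are left with the two alternating words. For even $j$ they rotate to zero. For odd $j$ rotation interchanges them, and $z^j=0$ says that twice their class is zero. The ideal generated by $z^{n-2}$ kills them when $j>n-2$, and adds nothing otherwise. So $H_a\neq0$ exactly when $p=2$ and $j\le n-2$ is odd. Since $a$ is odd, $j$ is odd exactly when $r$ is even.

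In type $D_4$ with $\psi$ of order $3$, the quotient by (2) is the exterior algebra on $x,y$. Its part of length two is spanned by $x\psi(x)$, which is the rotation of $x^2=0$. So $H_a=0$.

In type $E_6$ we eliminate $x=-(y+z)$, and we only need $j\le5$ because $h-2=10$. Extend a word by $w_{i+j}=\psi(w_i)$, and record whether consecutive letters are the same ($\mathsf s$) or different ($\mathsf d$). Rotation classes of words correspond to cyclic patterns of length $j$ with an odd number of $\mathsf d$'s. The relations $y^3=z^3=0$ kill the patterns containing $\mathsf{ss}$. The remaining relations are $w(y+z)^2=0$.
\begin{itemize}
\item For $j=2$ the only pattern is $\mathsf{sd}$, and the relation is $4\,\mathsf{sd}=0$.
\item For $j=3$ the only pattern is $\mathsf{ddd}$, and $w=y$ kills it.
\item For $j=4$ the only pattern is $\mathsf{sddd}$, and $w=y^2$ kills it.
\item For $j=5$ the patterns are $\mathsf{ddddd}$ and $\mathsf{sdsdd}$. The relations are $\mathsf{ddddd}+\mathsf{sdsdd}=0$ and $2\,\mathsf{sdsdd}=0$.
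\end{itemize}
So $p=2$ and $ar\in\{1,4\}$. Since $a$ is odd, $a=1$.

\textbf{Case (II).} Put $\ell=2+ar$. As in Lemma~\ref{lem:words}, every twisted cycle equals $0$ or $\pm\varepsilon^\ell$ in $H_a$, and $\varepsilon^{2m}=0$. Rotating $r$ times gives $\varepsilon^\ell=-\varepsilon^\ell$. If $a$ is even, then $\varepsilon^\ell=\pm x^{\ell/2}$ rotates into an arm and vanishes.

Now let $p=2$, let $a$ be odd and let $\ell<2m$. Send every twisted cycle of level $a$ to $1$. This respects rotation and the mesh relations with two terms. The relation at a tip cannot occur, since a walk from $i$ to $\phi(i)$ containing it has length at least $2m+1$. Hence $H_a\neq0$.
\end{proof}

We record one feature of the table:
\begin{equation}\label{eq:prime}
p\nmid a\quad\text{for all }a\in L.
\end{equation}

\section{Normal Forms of Relations}\label{sec:normal}
Add to $\Gamma$ an arrow $\eta_v:\tau v\to v$ of length $2$ for each $v$. Let $M$ be the $F$-bimodule spanned by the paths of length at most $h$ that contain exactly one new arrow. Each $R\in\Rel$ gives a bimodule map $\partial_R:M\to F$ with $\partial_R(\eta_v)=R_v$.

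Let $\U$ be the group of pairs $(u,u')$ of the following kind. The map $u$ is an automorphism of $F$ that fixes the vertices and sends each arrow to itself plus longer paths. The map $u'$ is a $u$-semilinear automorphism of $M$ that sends each $\eta_v$ to itself plus longer paths. This is a connected unipotent group. It acts on $\Rel$ by $\partial_R\mapsto u\partial_Ru'^{-1}$, and also on each quotient $\Rel/C_{>a}$.

Relations in one orbit define isomorphic algebras. The image of the differential of the orbit map at $R$ is $T_R$, so the codimension of $\U R$ in $\Rel$ is at most $\codim T_R=\dim C/T_R$.

Write $L=\{a_1<\dots<a_l\}$, and consider the slice
\[
\Sigma=\Big\{\mu+\sum_{a\in L}\lambda_af_a\ \Big|\ \lambda_a\in k\Big\}.
\]
The \emph{order} of a point of $\Sigma$ is the least $a$ with $\lambda_a\ne0$. The order of $\mu$ is $\infty$.

\begin{mylemma}\label{lem:slice}
Every $R\in\mu+C_{\ge b}$ lies in the orbit of a point of $\Sigma$ of order at least $b$.
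\end{mylemma}

\begin{proof}
Take an element of $\U$ that changes the arrows and the $\eta_v$ only by paths that are longer by exactly $aq$. It leaves the levels of $R$ below $a$ unchanged, and we can choose it to add any given element of $T_\mu\cap C_a$ in level $a$. Now use Theorem~\ref{thm:H} for $a=b,b+1,\dots$ in turn.
\end{proof}

Let $E$ be the derivation of $F$ with $E(\alpha)=\alpha$ for arrows starting at a height divisible by $q$, and $E(\alpha)=0$ for the other arrows. It multiplies each $\mu_v$ by a scalar $c_v$, and it multiplies a twisted cycle of level $a$ ending in $v$ by $c_v+a$. Therefore
\begin{equation}\label{eq:euler}
E(R)\equiv af\pmod{(R)}\qquad\text{for }R=\mu+f,\ f\in C_a.
\end{equation}

\begin{myprop}\label{prop:order}
Let $R\in\Sigma$ have order $a<\infty$ and put $\ell=2+aq$. Then $\Lambda_R/\rad^{\ell}\cong\Lambda_\mu/\rad^{\ell}$, but $\Lambda_R/\rad^{\ell+1}\not\cong\Lambda_\mu/\rad^{\ell+1}$.
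\end{myprop}

\begin{proof}
The first claim is clear. Consider a derivation of an algebra with quiver $\Gamma$ that preserves the radical and kills a complete set of primitive orthogonal idempotents. Modulo $\rad^2$ it multiplies each arrow $\alpha:v'\to v$ by a scalar $c(\alpha)$. Call the derivation \emph{essential} if there is no function $b$ on $\Gamma_0$ with $c(\alpha)=b(v)-b(v')$. Having an essential derivation is invariant under isomorphism.

The derivation $E$ induces an essential derivation of $\Lambda_\mu/\rad^{\ell+1}$. Indeed, on $\Z\Delta$ its scalars come from $b(i,t)=\lceil t/q\rceil$, and $b(gv)=b(v)+1$. We show that $\Lambda_R/\rad^{\ell+1}$ has no essential derivation.

Suppose that it has one. After conjugating we may assume that it kills the vertices. Lift it to $D=D_0+D_+$ on $F$, where $D_0(\alpha)=c(\alpha)\alpha$ and $D_+$ is positive. Then $D(R_v)\in(R)+\m^{\ell+1}$. In length two this gives $D_0(\mu_v)=c'_v\mu_v$ for some scalars $c'_v$. So by Lemma~\ref{lem:cobound} the function $c$ comes from a function $b$ on $\Z\Delta$. The difference $\kappa=b(gv)-b(v)$ is constant, and $\kappa\neq0$ because the derivation is essential.

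Now $D_0$ multiplies a twisted cycle of level $a$ ending in $v$ by $c'_v+a\kappa$. Moreover,
\[
D(R)-\sum_vc_v'R_v\in\m RF+FR\m+\m^{\ell+1}.
\]
Comparing the terms of length $\ell$ gives $a\kappa\lambda_af_a\in T_\mu$. This contradicts \eqref{eq:prime} and Theorem~\ref{thm:H}.
\end{proof}

So the order depends only on the algebra. By Lemma~\ref{lem:slice} it is defined for every $R\in\Rel$.

\begin{myprop}\label{prop:orbit}
If $R$ has order $a_i$, then $i\le\codim T_R\le l$. Suppose that $\codim T_R=i$ for one $R$ of order $a_i$. Then the same holds for all relations of order $a_i$, and they all define isomorphic algebras.
\end{myprop}

\begin{proof}
The codimension of $T_R$ is constant on orbits, so we may assume $R\in\Sigma$. Modulo $C_{>a_i}$ the spaces $T_R$ and $T_\mu$ agree, which gives the lower bound. Every homogeneous element of $T_\mu$ is the lowest term of an element of $T_R$, which gives the upper bound.

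Suppose that $\codim T_R=i$. Orbits of unipotent groups on affine varieties are closed \cite{Ro}. So $O=\U R$ is closed of codimension at most $i$, and every component of $O\cap\Sigma$ has dimension at least $l-i$.

The image $\bar O$ of $O$ in $\Rel/C_{>a_i}$ is also an orbit, hence closed. Let $\bar\Sigma$ be the image of $\Sigma$. By Proposition~\ref{prop:order}, the set $\bar O\cap\bar\Sigma$ lies in the punctured line $\{\mu+\lambda f_{a_i}\mid\lambda\ne0\}$. Being closed in $\bar\Sigma$, it is finite. So $O\cap\Sigma$ lies in finitely many translates of the span of $f_{a_{i+1}},\dots,f_{a_l}$. This span has dimension $l-i$, and hence $O$ contains the whole translate through $R$.

Finally, multiply all arrows by $t\in k^\times$ and the relation by $t^{-2}$. This changes neither the algebra nor the codimension, and it multiplies $\lambda_a$ by $t^{aq}$. For a suitable $t$ it moves any point of $\Sigma$ of order $a_i$ into that translate.
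\end{proof}

\section{Removing Terms of Higher Level}\label{sec:removing}
In this section we verify the hypothesis of Proposition~\ref{prop:orbit}.

\begin{myprop}\label{prop:points}
For each $i\le l$ there is a relation $R$ of order $a_i$ with $\codim T_R=i$.
\end{myprop}

We say that $R$ \emph{removes} $a\in L$ if $T_R$ has an element whose lowest term has non-zero class in $H_a$. If $R$ removes $a_{i+1},\dots,a_l$, then $\codim T_R\le i$. All relations below differ from $\mu$ only over the core. So for a positive derivation $D$ of $F'$, we can compute $D(R)$ modulo $I_R$ inside $A$.

\begin{mylemma}\label{lem:der}
There are positive derivations of $F'$ with the following effect. They send all letters not mentioned to zero.
\begin{enumerate}
\item $x\mapsto[w,x]$, where $g=\tau^{-1}$, $x$ is a letter and $w\in\rad A$.
\item $x\mapsto x^NE(x)$ for all letters $x$ of a given $\phi$-orbit of arms, where $b\geq1$, $\phi^b=1$ and $N=bq/2$.
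\end{enumerate}
\end{mylemma}

\begin{proof}
(1) Write $x=\alpha\alpha^*$, and put $D(\alpha)=w\alpha$ and $D(\alpha^*)=-\alpha^*w$. Then $D(\alpha^*\alpha)=0$.

(2) Consider an arm together with the edge joining it to the core. At each of its vertices let $\xi$ be the outward loop, with signs alternating along the arm and $\xi=0$ at the tip. By the mesh relations $\xi$ commutes with the arrows of the arm. Since $\tau^{-N}=g^b$, the element $\xi^N$ consists of cycles in $\Gamma$. Put $D(\alpha)=\xi^NE(\alpha)$ on these arrows. Then $D(\mu_v)=\xi^NE(\mu_v)=0$ in $F'$.
\end{proof}

\begin{mylemma}\label{lem:AD}
Let $\Delta$ be of type A or D, and let $a<a+b$ be elements of $L$. Then $R=\mu+f_a$ removes $a+b$.
\end{mylemma}

\begin{proof}
We have $p=2$, with $a$ odd and $b$ even. Put $N=bq/2$.

\textbf{Type A.} Let $B=e\Lambda_Re$. In case (I) the relations express one of the two letters at each vertex through the others. In case (II) they express $x$ through $\varepsilon$. So $B$ is a quotient of the path algebra of an oriented cycle with $r$ vertices. The sum $\pi$ of the $r$ cycles of length $r$ is central in $B$. Each letter is a path of the oriented cycle times a unit of $k[\pi]$.

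A path $x^N$ along an arm runs $b/2$ times through every letter of $\Gamma$, wherever it starts. So there is one central element $\zeta\in k[\pi]$ such that each such path starting at $v$ equals $\zeta e_v$. Take $D$ from Lemma~\ref{lem:der}(2), and in case (II) also put $D(\varepsilon)=x^NE(\varepsilon)$. As a map $A\to B$ this derivation is $\zeta E$. By \eqref{eq:euler} we get $D(R)\equiv a\zeta f_a\equiv x^Nf_a$ modulo $I_R$. The class of $x^Nf_a$ is that of $f_{a+b}$.

\textbf{Type D.} Here $N=br$ is even, and $(x+y)^N=(xy)^{N/2}+(yx)^{N/2}$ commutes with $x$ and $y$. Write $x=\alpha\alpha^*$. We have $\alpha^*\alpha=0$ in $F'$, and so $\alpha^*(x+y)^N\alpha=0$. We may therefore put $D(\alpha)=(x+y)^NE(\alpha)$ and $D(\alpha^*)=0$, and likewise for $y$. On the arm of $z$ we use Lemma~\ref{lem:der}(2).

Then $D(R)$ is concentrated at the mesh starting at height $0$. The word $f_a$ has $a+1$ letters starting at heights divisible by $q$. Hence
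\[
D(R)=(x+y)^{N+1}+z^{N+1}+(a+1)(x+y)^Nf_a.
\]
Modulo $I_R$ we may replace $z$ by $x+y+f_a$ at the heights divisible by $q$, and by $x+y$ at the other heights. The word $z^{N+1}$ has $b+1$ letters of the first kind. So it equals $(x+y)^{N+1}$, plus $b+1$ terms $(x+y)^nf_a(x+y)^{N-n}$, plus longer terms.

By Lemma~\ref{lem:words}, each of these $b+1$ terms has the class of $(x+y)^Nf_a$, which is the class of $f_{a+b}$. So $D(R)$ is congruent to an element whose lowest term has class $(a+b+2)f_{a+b}=f_{a+b}$.
\end{proof}

In type E we first find relations whose tangent space is easy to describe. For $d=1$ we use the multiplicative relation of \cite{CBS}.

\begin{mylemma}\label{lem:good}
Let $\Delta$ be of type E and $g=\tau^{-1}$. Let $d=1$, or let $p=2$ and $d$ be even. There is $R\in\mu+C_{\ge2d-1}$ with the following properties.
\begin{enumerate}
\item $z=-(x+y+U^d)$ holds in $\Lambda_R$.
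\item $T_R$ contains $[A,A]$ and the powers $x^n,y^n,z^n$ for $n\ge2$.
\end{enumerate}
\end{mylemma}

\begin{proof}
We choose $R$ so that, modulo $I_R$, the following two statements hold. The derivation of Lemma~\ref{lem:der}(1) sends $R$ to an element of $[A,A]$ that equals $[w,x]$ plus longer terms. The derivation of Lemma~\ref{lem:der}(2) sends $R$ to $x^{N+1}$, modulo $[A,A]$ and higher powers of $x$. The same is required for $y$ and $z$. Since $[A,A]=[A,x]+[A,y]+[A,z]$, descending induction on the length then gives (2).

If $p=2$ and $d$ is even, take $R_\omega=x+y+z+U^d$. For every derivation $D$ we have $D(U^d)\equiv dU^{d-1}D(U)=0$ modulo $[A,A]$, so both statements hold.

If $d=1$, put $X=1+x$, $Y=1+y$ and $Z=1-z$, and take $R_\omega=XYZ^{-1}-1$. Then (1) holds. Modulo $I_R$, the three derivations of the first kind send $R$ to
\[
w-XwX^{-1},\qquad X(w-YwY^{-1})X^{-1},\qquad ZwZ^{-1}-w.
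\]
The three derivations of the second kind send $R$ to $x^{N+1}X^{-1}$, $Xy^{N+1}Y^{-1}X^{-1}$ and $z^{N+1}Z^{-1}$. These have the required form.
\end{proof}

\begin{mylemma}\label{lem:E}
Let $R$ be as in Lemma~\ref{lem:good}.
\begin{enumerate}
\item If $p=2$ and $d\in\{1,2,4\}$, then $R$ removes every $a\in L$ with $a>2d-1$.
\item If $p=3$, $d=1$ and $\Delta=E_8$, then $R$ removes $8$.
\end{enumerate}
\end{mylemma}

\begin{proof}
We write $\equiv$ for congruence modulo $T_R$. Recall that the $p$-th power map is well defined and additive on $A/[A,A]$.

(1) For $n\geq1$ we have $0\equiv z^{2^n}\equiv x^{2^n}+y^{2^n}+U^{2^nd}\equiv U^{2^nd}$. This removes the classes with $j=4$ and $j=8$ whenever $j>2d$.

It remains to treat $j=14$ in type $E_8$. For $w$ of length $10-2d$ in the letters we have
\[
0=wz^5\equiv w(x+y)^5+\sum_{n=0}^4w(x+y)^nU^d(x+y)^{4-n}+\text{longer terms}.
\]
We choose $w$ so that the first term is a sum of commutators. For $d=1$ take $w=VUV$, which occurs twice in the necklace $UVUV^2$ and in no other necklace of length $13$. For $d=2$ take $w=V^2$, which occurs twice in $UV^3$ and not in $U^4V$. For $d=4$ take $w=xy+y^2$, whose two terms occur three times and once in $U^2V$, the only necklace of length $7$. In each case the counting rule gives an even coefficient.

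The second term has length $14$ in the letters. Its coefficient at a necklace counts the occurrences of $w$ in one minimal period, each weighted by the number of occurrences of $U^d$ in the complementary word. Counting gives
\[
3W_3+2W_5\quad(d=1),\qquad 3W_2+2W_5\quad(d=2),\qquad 3W_1+7W_2+3W_3\quad(d=4).
\]
All three are non-zero by \eqref{eq:14}.

(2) Modulo commutators, $(x+y+U)^2=y^2+2U+2V+U^2$. Cubing this gives $0\equiv z^6\equiv2U^3+2V^3+U^6$. We also have $0\equiv z^3\equiv-U^3$. Hence $2V^3+U^6\in T_R$, and its lowest term is $2f_8$.
\end{proof}

\begin{proof}(Proposition~\ref{prop:points})
For $i=l$ we can take $\mu+f_{a_l}$, by Proposition~\ref{prop:orbit}. For $i<l$ it is enough to find $R$ of order at least $a_i$ that removes $a_{i+1},\dots,a_l$. Indeed, then $\codim T_R\le i$. By Proposition~\ref{prop:orbit} and the equality $\codim T_\mu=l$, the order is then exactly $a_i$ and the codimension is exactly $i$.

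Types A and D are covered by Lemma~\ref{lem:AD}. In type E the table shows that $l\ge2$ in only two situations. The first is $g=\tau^{-1}$, which is covered by Lemmas~\ref{lem:slice}, \ref{lem:good} and~\ref{lem:E}. The second is $\Delta=E_8$, $p=3$ and $g=\tau^{-2}$, where $L=\{1,4\}$.

For the second situation we start from $g=\tau^{-1}$ and $R=\mu+V$. We already know that $\codim T_R=1$, by Proposition~\ref{prop:orbit} and the first situation. Since $T_R+C_{>2}$ also has codimension $1$, we get $C_{>2}\subset T_R$. So $V^3=D(R)+w$ with $D$ positive and $w\in I_R$.

All paths in $R$ and $V^3$ have length $2$ modulo $4$. We may therefore assume that $D$ raises lengths by multiples of $4$, and that $w$ is a sum of terms $w'R_vw''$ in which the lengths of $w'$ and $w''$ add up to a multiple of $4$. The equation then lifts to the double cover $\Z\Delta/\langle\tau^{-2}\rangle$. For the lift $\tilde R$ of $R$, it shows that $T_{\tilde R}$ contains the sum of the two lifts of $V^3$. This sum has class $2f_4\ne0$, so $\tilde R$ removes $4$.
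\end{proof}

\section{Classification of Finite Triangulated Categories}\label{sec:class}

\begin{mythm}\label{thm:main}
Let $\Gamma=\Z\Delta/\langle g\rangle$ with $\Delta\neq A_1$. The Auslander algebra of a finite triangulated category with Auslander-Reiten quiver $\Gamma$ is isomorphic to exactly one of $\Lambda_\mu$ and $\Lambda_{\mu+f_a}$ with $a\in L$, and all of these occur. There are exactly $1+|L|$ such categories up to $k$-linear equivalence, and exactly $1+|L|$ algebraic ones up to triangle equivalence.
\end{mythm}

\begin{proof}
By Proposition~\ref{prop:mesh} and Lemma~\ref{lem:slice}, the Auslander algebras are the $\Lambda_R$ with $R\in\Sigma$. Relations of different orders give non-isomorphic algebras, by Proposition~\ref{prop:order}. Relations of the same order give isomorphic algebras, by Propositions~\ref{prop:orbit} and~\ref{prop:points}. A finite triangulated category is $k$-linearly equivalent to the category of finitely generated projective modules over its Auslander algebra. The last assertion follows from Theorem~\ref{thm:HM}.
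\end{proof}

\begin{mycor}\label{cor:standard}
If $p\notin\{2,3,5\}$, then every finite triangulated category is standard. Every connected algebraic one is triangle equivalent to an orbit category $\mathcal{D}^b(k\Delta\mathrm{-mod})/\Phi$ for some autoequivalence $\Phi$.
\end{mycor}

\begin{proof}
In these characteristics $L$ is always empty. Amiot \cite{Am} proved the second statement for standard categories.
\end{proof}

\begin{mycor}\label{cor:species}
Let $\K$ be a perfect field of characteristic other than $2,3,5$. Let $\Lambda$ be a finite dimensional self-injective $\K$-algebra such that $\Omega^3$ of every non-projective simple module is simple. Then $\Lambda\cong\gr\Lambda$, where $\gr$ refers to the radical filtration. In particular, let $S$ be a $\K$-species of Dynkin type. Then every finite dimensional algebra $\Lambda$ with $\gr\Lambda\cong\Pi(S)$ is isomorphic to $\Pi(S)$.
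\end{mycor}

\begin{proof}
Let $k$ be an algebraic closure of $\K$. Since $\K$ is perfect, extension of scalars to $k$ commutes with taking radicals and preserves the hypothesis. By Theorems~\ref{thm:HM} and~\ref{thm:main}, each block of $\Lambda\otimes k$ is simple or Morita equivalent to a mesh algebra. So there is an isomorphism $\Lambda\otimes k\to\gr\Lambda\otimes k$ that induces the identity on the associated graded algebras.

These isomorphisms form a torsor, defined over $\K$, under the reduced group of automorphisms of $\gr\Lambda$ that induce the identity on the associated graded algebra. This group is unipotent. It is connected, because the grading contracts it to the identity. Torsors under such groups over perfect fields have rational points \cite[III.2.1]{Se}, and so $\Lambda\cong\gr\Lambda$.

Now suppose that $\gr\Lambda\cong\Pi(S)$. Then $\Lambda$ is self-injective, by the socle argument in Proposition~\ref{prop:mesh}. The sequences \eqref{eq:four} over $\Pi(S)$ from \cite{So} lift to filtered exact sequences over $\Lambda$. So the first part applies.
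\end{proof}

\section{Computations and Comparison with Known Lists}\label{sec:examples}

\begin{myex}
Let $g=\tau^{-1}$, so that we are deforming the preprojective algebra. The number $1+|L|$ of isomorphism classes is as follows.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
 & $A_n$ & $D_n$ & $E_6$ & $E_7$ & $E_8$\\\hline
$p=2$ & $1$ & $\lfloor n/2\rfloor$ & $2$ & $4$ & $5$\\
$p=3$ & $1$ & $1$ & $2$ & $2$ & $3$\\
$p=5$ & $1$ & $1$ & $1$ & $1$ & $2$
\end{tabular}
\end{center}
These are also the numbers of rational double points of each type in Artin's classification \cite{Ar}. For $g=\rho$, $\tau^{-1}\phi$ and $\tau^{-2}$ the table similarly matches the numbers of simple plane curve singularities in \cite{GK}. For example, in characteristic $2$ the quiver $\Z A_{2m}/\langle\rho\rangle$ carries $m$ categories, as in \cite{BES2}. This suggests that the singularity categories realize each class exactly once. We do not prove that here.
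\end{myex}

\begin{myex}
Let $\Delta=E_6$, $g=\tau^{-1}$ and $p=2$. The non-standard algebra $\Lambda$ has the relation $x+y+z+xy=0$ at the branch vertex. One can check directly that $\Lambda\not\cong\Pi$. By Theorem~\ref{thm:Sch} the space $\Pi/[\Pi,\Pi]$ has dimension $7$, with a basis given by the six vertices and $xy$. In $\Lambda$ each letter is a sum of commutators, and hence so is $xy$. So $\Lambda/[\Lambda,\Lambda]$ has dimension $6$.
\end{myex}

\begin{myex}
Let $\Gamma=\Z D_{3m}/\langle\tau^{-(2m-1)}\rangle$ with $m\ge2$. For $p=2$ we have $L=\{1\}$, because $2m-1\le3m-3<3(2m-1)$. For $p\neq2$ the set $L$ is empty. So there is exactly one non-standard category with this quiver, and it exists only in characteristic $2$. This is the quiver and the characteristic of Riedtmann's non-standard self-injective algebras \cite{Ri}.
\end{myex}

\end{document}
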